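# Exponential mixing by transport noise from one-point controllability

Claude

*Autonomous unpublished manuscript*

**Abstract.** Gess and Yaroslavtsev proved exponential mixing and stabilization by transport noise under three hypotheses: nondegeneracy of the two-point motion, nondegeneracy of the normalized tangent flow, and a $C^{2+\beta}$ covariance. We assume only that the smooth noise fields have bounded covariance and can steer a single particle anywhere. We show that the same conclusions can then fail only if the noise has, locally, an isometric factor. On tori, in dimension at most three, and on many other manifolds, this gives a necessary and sufficient condition. In particular, on $\mathbb T^d$ every controllable family of mean-zero fields mixes exponentially.

## 1. Results

### 1.1 Setting

Let $M$ be a closed connected Riemannian manifold of dimension $d\ge2$, with normalized volume $m$. Let $(\sigma_k)$ be a finite or countable family of smooth divergence-free vector fields with
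$$\sup_x\sum_k|\sigma_k(x)|^2<\infty. \tag{1}$$
For $0<\kappa\le1$ consider
$$du+b\cdot\nabla u\,dt+\sum_k\sigma_k\cdot\nabla u\circ dW^k=\kappa\,\mathrm{div}(a\nabla u)\,dt. \tag{2}$$
Here $a(x)\ge I$ is symmetric and $b(t,x)$ is divergence-free. Both are deterministic, bounded and measurable. We read (2) in Itô form, with correction $\frac12\mathrm{div}(Q\nabla u)$, where $Q=\sum\sigma_k\otimes\sigma_k$. The variational theory [LR] gives a unique solution, and almost surely
$$\tfrac{d}{dt}\|u\|^2=-2\kappa\langle a\nabla u,\nabla u\rangle. \tag{3}$$
Unmarked norms are $L^2$ norms. The solution map $S_t$ is thus a random contraction of the space $L^2_0$ of mean-zero functions. It is always considered on that space.

Let $G$ be the group generated by the flows $e^{t\sigma_k}$. Call the noise **controllable** if $G$ is transitive on $M$. This holds whenever the $\sigma_k$ and their brackets span every tangent space.

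Put $\sigma_k^{(2)}=\sigma_k(x)\cdot\nabla_x+\sigma_k(y)\cdot\nabla_y$. Let $\mathcal S$ be the space of smooth symmetric functions on $M^2$ with $\int F(x,y)\,dm(y)=0$. Define
$$\mathcal E(F)=\tfrac12\sum_k\|\sigma_k^{(2)}F\|^2,\qquad \lambda=\inf\{\mathcal E(F):F\in\mathcal S,\ \|F\|=1\}.$$
By Theorem 2 below, $\lambda>0$ is equivalent to exponential mixing uniformly in $\kappa$.

### 1.2 Previous results

Gess and Yaroslavtsev [GY], building on [BS, DKK], proved almost sure exponential mixing and enhanced dissipation for $b=0$ and small $\kappa$. They assume:

- **(A)** ellipticity of the two-point motion at every off-diagonal pair;
- **(B)** ellipticity of the normalized tangent flow;
- **(C)** roughly, $C^{2+\beta}$ regularity of the covariance.

For finitely many fields, (A) and (B) may be replaced by Hörmander conditions (A′) and (B′).

Later work falls into three groups.

- **General random dynamics.** The criteria of [BCG, BFPS] use ergodic properties of the two-point and projective processes. The spectral gap theorems of [DD, Erg] assume that every covector is expanded on average. Stability under small perturbations, including diffusion, is proved in [ACF].
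- **Fourier noise.** Luo, Tang and Zhao [LTZ] treat homogeneous noise on $\mathbb T^d$ with radially symmetric coefficients. They obtain explicit rates and include rough Kraichnan spectra.
- **A qualitative criterion.** Coti Zelati, Hairer and Villringer [CHV] show that noise on $\mathbb T^d$ dissipates in time $o(1/\kappa)$ if and only if it has no nonzero finite-dimensional invariant subspace of mean-zero $H^1$ functions. This gives no rate.

I know of no earlier geometric characterization of exponential mixing for general transport noise.

### 1.3 New results

Consider three obstructions.

- **(O1)** Some finite-dimensional subspace of $C^\infty(M)$ contains a nonconstant function and is invariant under all $\sigma_k\cdot\nabla$.
- **(O2)** There is a nonzero smooth closed 1-form $\omega$ such that each function $\omega(\sigma_k)$ is constant.
- **(O3)** There is a smooth 1-form $\omega$ with values in a compact simple Lie algebra $\mathfrak k$, surjective at each point, such that $d\omega(X,Y)=-[\omega(X),\omega(Y)]$ and each $\omega(\sigma_k)$ is constant.

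**Theorem 1.** *Let the noise be controllable.*

*(a) If none of (O1)–(O3) holds, then $\lambda>0$.*

*(b) If (O1) or (O2) holds, then $\lambda=0$.*

*(c) Suppose $d\le3$, or $\pi_1(M)$ is virtually solvable, or the Euler characteristic of $M$ is nonzero. Then $\lambda>0$ if and only if neither (O1) nor (O2) holds.*

**Theorem 2.** *Suppose $\lambda>0$, and let $s>0$ and $p\ge2$. For all $t\ge0$:*

*(i) $\mathbb E\langle S_tf,g\rangle^2\le e^{-\lambda t}\|f\|^2\|g\|^2$ for $f,g\in L^2_0$.*

*(ii) If $0<\gamma<\frac{\lambda s}{p(d+1+2s)}$, then almost surely $\|S_t\|_{H^s\to H^{-s}}\le De^{-\gamma t}$.*

*(iii) If $0<\gamma<\lambda/p$, then almost surely $\|S_t\|_{L^2\to L^2}\le D'\kappa^{-3d/(4p)}e^{-\gamma t}$.*

*The random constants $D,D'$ do not depend on $t$, and their $p$-th moments are bounded uniformly in $\kappa\in(0,1]$.*

*Conversely, let $b=0$ and $\gamma>0$. Suppose that, along a sequence $\kappa\to0$, one has $\mathbb E|\langle S_tf,f\rangle|\le C_{f,\kappa}e^{-\gamma t}$ for every smooth mean-zero $f$. Then $\lambda\ge\gamma$.*

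Statement (ii) is the mixing conclusion of [GY]. Taking $\kappa=A^{-2}$ and rescaling time, (iii) is their stabilization conclusion: noise of amplitude $A$ gives decay at rate $\gamma A^2$. By the converse, each of these conclusions is equivalent to $\lambda>0$. The rates do not depend on the drift $b$.

In the setting of [GY], solutions converge to the inviscid solution as $\kappa\to0$ [GY, §3]. There (i) and (ii) extend to $\kappa=0$ by Fatou's lemma.

**Corollary 3.** *If the noise is controllable and the fields $\sigma_k^{(2)}$ satisfy Hörmander's condition at a single pair $(x,y)$, then $\lambda>0$. In particular, on any $M$ and under (1), condition (A) or (A′) alone suffices. Conditions (B), (B′) and (C) are not needed.*

**Corollary 4.** *Let the noise be controllable.*

*(a) On $\mathbb T^d$, $\lambda=0$ if and only if there are $v\in\mathbb R^d\setminus\{0\}$ and $\chi\in C^\infty(\mathbb T^d)$ such that every $\sigma_k\cdot(v+\nabla\chi)$ is constant.*

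*(b) On $\mathbb T^d$, if all $\sigma_k$ have mean zero, then $\lambda>0$.*

*(c) On a surface of negative Euler characteristic, $\lambda>0$.*

Section 6 gives an exponentially mixing noise for which (A′), (B′) and coexpansion on average all fail. It also gives a noise that satisfies the criterion of [CHV] but has $\lambda=0$.

**Limitations.** The lower bound on $\lambda$ is not effective. Non-controllable noise is not classified. Outside the manifolds of Theorem 1(c), I do not decide the case in which only (O3) holds.

**Method.** We take a smallest invariant subbundle $E\subset TM$ such that all Lyapunov exponents on $TM/E$ vanish. If $E$ is not bracket-generating, it generates a foliation, from which we extract an obstruction (§3). Otherwise covectors on $E$ are expanded (§4), and a subelliptic estimate rules out almost invariant functions of high frequency (§5).

Theorem 1 is a nonlinear analogue of the criterion of Bekka and Guivarc'h for affine actions [BG]. The case distinction in §3 comes from Molino's theory [Mo]. Section 4 follows Furstenberg and Kifer [FK]. Section 5 adapts the comparison between linear drift and diffusive growth in Hilbert space used by Naor and Peres [NP]. PDE estimates for the two-point equation, as in §7, appear in [R, LTZ, CHV].

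## 2. Preliminaries

A **system** consists of:

- a closed connected manifold $M$ of positive dimension;
- a smooth positive probability density $m$;
- smooth $m$-preserving fields $Y_i$, tending to $0$ in $C^\infty$, such that $Y_1,\dots,Y_p$ span every tangent space for some $p$.

Its group $G$ is generated by the flows of the $Y_i$.

Controllable noise defines a system with the same $G$. Indeed, by the orbit theorem [Su], the fields $g_*\sigma_k$ with $g\in G$ span every tangent space. By compactness, finitely many of them suffice. List these, followed by small nonzero multiples of all the $\sigma_k$, and pad with zeros if necessary.

For a system, (O1)–(O3) are understood with $Y_i$ in place of $\sigma_k$. They imply the same statements for the $\sigma_k$.

Put $\Theta_t=e^{t_1Y_1}\circ\dots\circ e^{t_pY_p}$. For small $t\in\mathbb R^p$, the map $t\mapsto\Theta_tx$ is a submersion for every $x$. Hence, if $\varphi$ is a smooth probability density supported near $0$, the operator
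$$Jf(x)=\int\varphi(t)f(\Theta_tx)\,dt$$
has a smooth kernel. Also $Jf\to f$ in $L^2$ as $\varphi$ concentrates at $0$.

A **$G$-bundle** is a bundle obtained from $TM$ by taking invariant subbundles, quotients and duals. Any $G$-invariant family of subspaces $V_x$ of a $G$-bundle is a smooth subbundle, because $V_{\Theta_tx}=\Theta_tV_x$. In particular, the brackets of an invariant subbundle of $TM$ span the tangent bundle of an invariant foliation. The foliation by points is allowed.

Let $\mu$ be the law of $e^{tY_i}$, where $t$ is uniform on $[-1,1]$ and, independently, $i=j$ with probability $2^{-j}$. This measure is symmetric.

**Lemma 5.** *(a) The only $\mu$-stationary probability on $M$ is $m$.*

*(b) Let $\nu_x$ be a measurable family of probabilities on the Grassmannians of the fibres of a $G$-bundle. Suppose $g_*\nu_x=\nu_{gx}$ for $\mu\otimes m$-a.e. $(g,x)$. Then the family has a continuous version satisfying this identity for all $g\in G$ and all $x$.*

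*Proof.* (a) By the submersion property, the $p$-step law from $x$ dominates a fixed multiple of $m$ on a ball of fixed radius about $x$. By connectedness, some iterate dominates a fixed multiple of $m$ on all of $M$. Doeblin's criterion applies.

(b) By Fubini, $\int\varphi(t)(\Theta_t^{-1})_*\nu_{\Theta_tx}\,dt=\nu_x$ for a.e. $x$. Locally we may use $y=\Theta_tx$ as part of the integration variables. Then $x$ enters only through continuous factors, so the left side is weakly continuous in $x$. The identity extends by continuity to every $e^{tY_i}$ and every $x$. ∎

The next observation is classical and also underlies [CHV].

**Lemma 6.** *If there is a nonconstant $G$-invariant $F\in L^2(M^2)$, then (O1) holds.*

*Proof.* An invariant $f\in L^2(M)$ equals $Jf$, so it is smooth and hence constant. The Hilbert–Schmidt operator $T$ with kernel $F$ commutes with $G$. Thus $T1$ and $T^*1$ are constant, and $T$ restricts to a nonzero operator on $L^2_0$.

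An eigenspace $V\subset L^2_0$ of $T^*T$ with positive eigenvalue is finite-dimensional and $G$-invariant. For concentrated $\varphi$, the operator $J$ maps $V$ onto itself. So $V\subset C^\infty$, and differentiating the flows gives (O1). ∎

For a $G$-bundle $V$, let $\Lambda(V)$ be the top Lyapunov exponent of the $\mu$-random walk on $V$, over the ergodic measure $m$. Set $\Lambda(0)=0$.

The map $g\mapsto\int\log|\det(g|_{V_x})|\,dm$ is a homomorphism and $\mu$ is symmetric. So the exponents of $V$ sum to zero. Thus $\Lambda(V)\ge0$, with equality exactly when all exponents vanish. The exponents of a block-triangular cocycle are those of its diagonal blocks. Consequently,
$$\text{the property }\Lambda=0\text{ passes to invariant subbundles, quotients, extensions and duals.} \tag{4}$$

We use two known results.

**Invariance principle** (Ledrappier [L]). If all exponents of $V$ coincide, the disintegration $(\nu_x)$ of a stationary measure on $\mathbb P(V)$ satisfies $g_*\nu_x=\nu_{gx}$ almost everywhere. By Lemma 5, if $V\ne0$ and $\Lambda(V)=0$, there is therefore an everywhere equivariant family of probabilities on the spaces $\mathbb P(V_x)$.

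**Furstenberg's lemma** [F]. If a linear group preserves a probability on projective space, then some nonzero subspace has a finite orbit, and its stabilizer acts on it by similarities of an inner product.

To obtain this form, consider the subspaces of least dimension that have positive mass, and take one of maximal mass. There are finitely many such subspaces. The restricted measure charges no proper subspace, so its projective stabilizer is compact by [F].

## 3. Vanishing transverse exponents give an obstruction

**Proposition 7.** *Suppose a system has an invariant foliation $\mathcal F$ of codimension $q\ge1$ whose normal bundle $\mathcal N$ satisfies $\Lambda(\mathcal N)=0$. Then one of (O1)–(O3) holds.*

*Proof.* The obstructions pull back along equivariant surjective submersions. They also descend from a connected $n$-sheeted cover, as follows.

For (O2) and (O3), the form is determined by the constants $\omega(Y_i)$, so it agrees on all sheets.

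For (O1), take the span of products of at most $n$ elements of the invariant space, and sum over fibres. The resulting space is finite-dimensional and invariant. If it contained only constants, the first $n$ power sums of a nonconstant element $f$ over each fibre would be constant. Then $f$ would take finitely many values, which is impossible.

We now induct on $q$, for all systems at once. By (4) and induction, we may assume that $\mathcal F$ is maximal among invariant foliations of positive codimension.

**Case 1: every leaf is dense.** Let $\mathfrak g$ be the Lie algebra generated by the $Y_i$. Its elements tangent to $\mathcal F$ form an ideal. Let $\mathfrak k$ be the quotient.

In a foliation chart, the transverse components of a field in $\mathfrak g$ depend only on the transverse coordinates. Choose $q$ fields in $\mathfrak g$ giving a basis of $\mathcal N$ at one point. The set where they fail to give a basis is a proper closed union of leaves, so it is empty. The coefficients of any other field of $\mathfrak g$ in this basis are constant on leaves, hence constant.

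Evaluation $\mathfrak k\to\mathcal N_x$ is therefore an isomorphism for each $x$. Its inverse defines a surjective $\mathfrak k$-valued 1-form $\omega$ such that, for $Y\in\mathfrak g$, the value $\omega(Y)$ is the class of $Y$. Evaluating on $\mathfrak g$ gives
$$d\omega(X,Y)=-[\omega(X),\omega(Y)].$$
Cartan's formula then gives
$$(e^{tY_i})^*\omega=e^{-t\,\mathrm{ad}\,\omega(Y_i)}\omega.$$
For any ideal $\mathfrak i\subset\mathfrak k$, the subbundle $\omega^{-1}(\mathfrak i)$ is thus involutive and invariant. By maximality, $\mathfrak k$ is either $\mathbb R$, which gives (O2), or simple.

Suppose $\mathfrak k$ is simple. Identify $\mathcal N$ with $M\times\mathfrak k$, apply the invariance principle, and average over $x$. This gives a probability on $\mathbb P(\mathfrak k)$ invariant under all $e^{t\,\mathrm{ad}\,\omega(Y_i)}$.

The subspace from Furstenberg's lemma has a finite orbit, so these one-parameter groups fix it. It is therefore an ideal, and equals $\mathfrak k$. Each $\mathrm{ad}\,\omega(Y_i)$ is then the sum of a scalar and a skew map. It is traceless because $\mathfrak k$ is simple, so it is skew. Hence $\mathfrak k$ is compact and (O3) holds.

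**Case 2: some leaf has closure $C\ne M$.** For small $\varepsilon$, the set $A=\bigcup_{|t|\le\varepsilon}\Theta_tC$ is a proper compact union of leaves with nonempty interior. For concentrated $\varphi$, the function $J1_A$ is smooth, nonconstant, and constant on leaves.

The differentials of all smooth leafwise constant functions span a nonzero invariant subbundle. Its annihilator is involutive and contains $T\mathcal F$, so it equals $T\mathcal F$ by maximality. Finitely many of these functions therefore define a map whose differential has kernel $T\mathcal F$. It follows that all leaves are compact with trivial holonomy.

By Reeb stability, the leaves are the fibres of a submersion onto a closed $q$-manifold $M'$. The fields and the measure project to a system on $M'$, and $\Lambda(TM')=0$.

Fix $o\in M'$. Apply the invariance principle and then Furstenberg's lemma to the stabilizer of $o$. We obtain a nonzero subspace $D_o\subset T_oM'$ with finite orbit under this stabilizer.

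The $G$-orbit $\hat M$ of $D_o$ in the Grassmann bundle is a connected finite cover of $M'$; the maps $\Theta_t$ provide local sections. The system lifts to $\hat M$, and $\Lambda(T\hat M)=0$. The tautological subbundle $D\subset T\hat M$ is invariant, and point stabilizers act on it by similarities. It suffices to find an obstruction on $\hat M$.

If $D$ is not bracket-generating, it generates an invariant foliation of codimension between $1$ and $q-1$. Induction applies.

Otherwise let $D=D^1\subset D^2\subset\cdots$ be the bracket filtration, with $D^0=0$. Suppose $g$ fixes $x$ and acts on $D_x$ with ratio $c$. Iterated brackets make $D^j_x/D^{j-1}_x$ an equivariant quotient of $D_x^{\otimes j}$. So all eigenvalues of $g$ on this quotient have modulus $c^j$. Volume preservation gives
$$1=|\det D_xg|=c^{\sum_j j\dim(D^j_x/D^{j-1}_x)},$$
and thus $c=1$.

Transporting the inner product on $D_x$ by $G$ now gives a smooth invariant metric on $D$. Its Carnot–Carathéodory distance is continuous by Chow's theorem. This distance is a nonconstant invariant function on $\hat M^2$, so Lemma 6 gives (O1). ∎

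## 4. A subbundle whose covectors expand

Let $E\subset TM$ be an invariant subbundle of least rank such that $\Lambda(TM/E)=0$. The action of $G$ on $E^*$ satisfies
$$|g\xi|=\max\{\xi(v):v\in E_x,\ |Dg\,v|\le1\},\qquad \xi\in E_x^*. \tag{5}$$

**Proposition 8.** *If $E\ne0$, there are $c>0$ and a symmetric finitely supported probability $\mu_0$ on $G$ such that*
$$\int\log|g\xi|\,d\mu_0(g)\ge2c\quad\text{for every unit }\xi\in E^*. \tag{6}$$

*Proof.* Every nonzero invariant subbundle $V\subset E^*$ has $\Lambda(V)>0$. Otherwise (4) would give $\Lambda(TM/V^\perp)=0$ for the smaller subbundle $V^\perp\subset E$.

Let $\nu$ be an ergodic stationary probability on $\mathbb P(E^*)$. Put $\alpha(\nu)=\iint\log|g\xi|\,d\mu\,d\nu$, using unit representatives $\xi$. By Lemma 5(a), $\nu=\int\nu_x\,dm$. Let $V_x$ be the span of the support of $\nu_x$.

Stationarity reads $\nu_x=\int g_*\nu_{g^{-1}x}\,d\mu(g)$. Hence $gV_x\subset V_{gx}$ almost everywhere. Integrating dimensions gives equality. By Lemma 5(b), applied to the Dirac masses at $V_x$, the family $V_x$ agrees a.e. with a nonzero invariant subbundle $V$.

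By Birkhoff's theorem, for almost every path and almost every $x$, $\nu_x$-almost every $\xi$ grows at rate $\alpha(\nu)$. Such covectors span $V_x$. Therefore $\alpha(\nu)=\Lambda(V)>0$. By ergodic decomposition, $\alpha>0$ for every stationary measure.

It follows that $\min_{|\xi|=1}\int\log|g\xi|\,d\mu^{*n}>0$ for some $n$. If not, take a minimizer $\xi_n$ for each $n$. Any limit point of $\frac1n\sum_{j<n}\mu^{*j}*\delta_{[\xi_n]}$ is then stationary with $\alpha\le0$, a contradiction.

Finally, approximate $\mu$ by a symmetric finitely supported $\mu'$, by truncating $i$ and discretizing $t$. For a fine enough approximation, $\mu_0=\mu'^{*n}$ satisfies (6). ∎

## 5. The high-frequency estimate

In this section $E$ is invariant, bracket-generating, and satisfies (6). For $F\in L^2(M^2)$ put
$$F^g(x,y)=F(gx,gy),\qquad \mathcal D(F)=\int\|F^g-F\|^2\,d\mu_0(g).$$

We regard $F$ as a function of $x$ with values in $L^2(M)$, and write $|F(x)|$ for the norm of its value. **Except in $F^g$, derivatives, projections and compositions in this section act only on $x$.**

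**Proposition 9.** *There is a constant $C$ such that, for every large integer $L$, some finite-rank orthogonal projection $\Pi_L$ of $L^2(M)$ satisfies*
$$\|(1-\Pi_L)F\|^2\le CL\,\mathcal D(F)+CL^{-1}\|F\|^2\quad\text{for all }F. \tag{7}$$

The proof localizes $F$ to windows of width $L$ in the logarithm of the frequency. Localization costs $L^{-2}$, while each high window has a gap of order $L^{-1}$.

Embed $M$ isometrically in $\mathbb R^r$. Let $X_1,\dots,X_r$ be the orthogonal projections of the coordinate vectors onto $E$, and set $|\nabla_EF|^2=\sum|X_iF|^2$. Then $|X_i|\le1$, and $|vF|\le|v|\,|\nabla_EF|$ for $v\in E$.

Let $\mathcal L=1+\sum X_i^*X_i$. By Hörmander's subelliptic estimates [H], this operator has compact resolvent and smooth eigenfunctions, and each Sobolev norm is controlled by a power of $\mathcal L$. These Hilbert-norm inequalities extend to Hilbert-valued functions. By Sobolev embedding there is an integer $N$ with
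$$\|F\|_{C^1}\le C\|\mathcal L^{N/2}F\|. \tag{8}$$

**Lemma 10.** *There are $c_1>0$ and $L_0$ with the following property. If $L\ge L_0$ and $0<h\le h_0(L)$, every $F$ in the spectral subspace $h^{-1}\le\mathcal L^{1/2}\le e^Lh^{-1}$ satisfies*
$$\mathcal D(F)\ge c_1L^{-1}\|F\|^2.$$

*Proof.* Normalize $\|F\|=1$. Constants $C$ are independent of $L$, $h$ and $F$. The symbols $o(\cdot)$ and $O(\cdot)$ refer to $h\to0$ with $L$ fixed, uniformly in $F$. We have
$$\|\nabla_EF\|\le e^L/h,\qquad h^{N+1}\|F\|_{C^1}=o(1). \tag{9}$$
In particular, replacing a map $\psi$ by one at distance $O(h^{N+1})$ changes $F\circ\psi$ by $o(1)$ in the supremum norm.

**Step 0: products of flows.** Let $\mathfrak n$ be the free nilpotent Lie algebra of step $N$ on finitely many generators $e_i$. View it as the space of Lie polynomials of degree at most $N$. Let $*$ be its Baker–Campbell–Hausdorff product.

Given smooth fields $Z_i$, let $\psi_{\tau,z}$ be the time-one map of the field obtained from $z\in\mathfrak n$ by substituting $\tau Z_i$ for $e_i$. By the Baker–Campbell–Hausdorff formula,
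$$\psi_{\tau,z'}\circ\psi_{\tau,z}\ \text{ and }\ \psi_{\tau,z*z'}\ \text{ have the same Taylor expansion in $\tau$ to order }N. \tag{10}$$
They therefore differ by $O(|\tau|^{N+1})$, as do their derivatives in $z,z'$, locally uniformly.

By Chow's theorem, every $z$ in a given compact subset of $\mathfrak n$ is a product of at most $K$ factors $c_je_{i_j}$ with $|c_j|\le K$. The constant $K$ does not depend on the fields. Thus, up to an error $O(|\tau|^{N+1})$, the map $\psi_{\tau,z}$ is a composition $\psi_1\circ\dots\circ\psi_K$ of flows $\psi_j=e^{\tau c_jZ_{i_j}}$. We will use
$$F\circ\psi_1\circ\dots\circ\psi_K-F=\sum_j(F\circ\psi_j-F)\circ\psi_{j+1}\circ\dots\circ\psi_K. \tag{11}$$
For small $\tau$, all these maps have Jacobians in $[1/2,2]$.

**Step 1: a lower bound on increments.** We claim that there are $R,c_2>0$, independent of $L$, such that for small $h$
$$\max_i\sup_{|t|\le R}\|F\circ e^{thX_i}-F\|\ge c_2. \tag{12}$$

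Use Step 0 with $Z_i=X_i$ and $\tau=R_0h$, where $R_0$ will be fixed below. Take a smooth compactly supported probability density $\zeta$ on $\mathfrak n$, and put
$$\bar F=\int\zeta(z)\,F\circ\psi_{\tau,z}\,dz.$$
Lebesgue measure is invariant under $*$. So (9) and (10) give
$$\tau X_i\bar F=\partial_t\big|_{t=0}\int\zeta(z)\,F\circ\psi_{\tau,(te_i)*z}\,dz+o(1)=\int\partial_t\big|_{t=0}\zeta((-te_i)*z)\,F\circ\psi_{\tau,z}\,dz+o(1).$$
Hence $\|\mathcal L^{1/2}\bar F\|\le C/\tau$ for small $h$, with $C$ independent of $R_0$. Since $\|\mathcal L^{-1/2}F\|\le h$, we get $|\langle F,\bar F\rangle|\le C/R_0$.

Fix $R_0=2C$. Then $\|F-\bar F\|\ge1/2$, so $\|F\circ\psi_{\tau,z}-F\|\ge1/2$ for some $z\in\operatorname{supp}\zeta$. Step 0 and (11) now give (12).

**Step 2: decomposition into contracted directions.** Let $n=\lceil2L/c\rceil$. In Steps 2 and 3, $\mathbb P$ and $\mathbb E$ refer to $g$ with law $\mu_0^{*n}$.

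For a unit covector $\xi\in E^*$, iterating (6) gives $\mathbb E\log|g\xi|\ge2cn$. Also $\log|g\xi|\le Cn$. Therefore
$$\mathbb P(|g\xi|\ge e^{2L})\ge2\delta,$$
with $\delta>0$ independent of $L$ and $\xi$.

Call a set $\mathcal G\subset\operatorname{supp}\mu_0^{*n}$ *large* if its probability is at least $1-\delta$. For a large set, $\max_{g\in\mathcal G}|g\xi|\ge e^{2L}$ for every unit $\xi$. By (5), the convex hull of
$$\bigcup_{g\in\mathcal G}\{v\in E_x:|Dg\,v|\le e^{-2L}\}$$
then contains the unit ball of $E_x$.

Fix $X\in\{X_1,\dots,X_r\}$. By Carathéodory's theorem, $X(x)=v_0+\dots+v_d$, where $|Dg_iv_i|\le e^{-2L}$ for some $g_i\in\mathcal G$. Extend $v_1,\dots,v_d$ to smooth sections $Z_i$ of $E$, and put $Z_0=X-\sum_{i\ge1}Z_i$. Then
$$X=Z_0+\dots+Z_d\ \text{ on }M,\qquad |Dg_iZ_i|\le2e^{-2L}\ \text{ near }x. \tag{13}$$

For fixed $L$ there are finitely many large sets. By compactness, we can choose a finite list of such decompositions and a small radius $\rho=\rho(L)$ with the following property. For every large $\mathcal G$ and every ball of radius $2\rho$, some decomposition in the list has all $g_i\in\mathcal G$ and satisfies (13) on that ball.

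Cover $M$ by balls $B$ of radius $\rho$ whose doubles have overlap bounded by a constant depending only on $M$.

**Step 3: an upper bound on increments.** Put
$$w_g(x)=|F^g(x)-F(x)|^2+h^2e^{-4L}|\nabla_EF|^2(gx).$$
The operator $P:F\mapsto\int F^g\,d\mu_0$ is a self-adjoint contraction, and $1-\theta^n\le n(1-\theta)$ on $[-1,1]$. Hence
$$\mathbb E\|F^g-F\|^2=2\langle(1-P^n)F,F\rangle\le n\mathcal D(F).$$
Together with (9), this gives
$$\mathbb E\int w_g\,dm\le n\mathcal D(F)+e^{-2L}. \tag{14}$$

Fix a ball $B$. By Markov's inequality, the set of $g$ satisfying
$$\int_{2B}w_g\le\delta^{-1}\,\mathbb E\int_{2B}w_g$$
is large. Choose a decomposition (13) from the list for this set and the ball $2B$.

Volume preservation in the second variable gives
$$|Z_iF^{g_i}(x)|\le|Dg_iZ_i(x)|\,|\nabla_EF|(g_ix).$$
Compare $F$ with $F^{g_i}$ at both ends of a flow line of $Z_i$. For $|\tau|\le Ch$ and small $h$, this yields
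$$\|F\circ e^{\tau Z_i}-F\|_{L^2(\frac32B)}\le3\|F-F^{g_i}\|_{L^2(2B)}+2|\tau|\,\|Z_iF^{g_i}\|_{L^2(2B)}\le C\Big(\mathbb E\int_{2B}w_g\Big)^{1/2}.$$

Now apply Step 0 and (11) with $z=e_0+\dots+e_d$. The constant $K$ depends only on $d$ and $N$. For $|t|\le R$ we obtain
$$\|F\circ e^{thX}-F\|^2_{L^2(B)}\le C\,\mathbb E\int_{2B}w_g+o(1).$$
The sizes of the $Z_i$ affect only the error term and how small $h$ must be. Both are uniform in $F$ because the list is finite.

Sum over $B$ and use (12) and (14):
$$c_2^2\le CL\,\mathcal D(F)+Ce^{-2L}+o(1).$$
Taking $L$ large and then $h$ small proves the lemma. ∎

*Proof of Proposition 9.* Let $P_j$ be the spectral projection of $\mathcal L^{1/2}$ on $[e^j,e^{j+1})$. Fix $g\in\operatorname{supp}\mu_0$ and write $UF=F^g$. Since $E$ is invariant, $U$ and $U^*=U^{-1}$ are bounded on the domain of $\mathcal L^{1/2}$. Therefore
$$\|P_iUP_j\|\le Ce^{-|i-j|}.$$

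Set $\phi(j)=\sqrt{2/L}\sin(\pi j/L)$ for $0\le j\le L$, and $\phi(j)=0$ otherwise. Then $\sum\phi(j)^2=1$ and $\|\phi(\cdot+l)-\phi\|_{\ell^2}\le C|l|/L$. For $k\in\mathbb Z$ put $F_k=\sum_j\phi(j-k)P_jF$, so that $\sum_k\|F_k\|^2=\|F\|^2$. We have
$$UF_k-(UF)_k=\sum_l\sum_j\big(\phi(j-k)-\phi(j+l-k)\big)P_{j+l}UP_jF.$$
For fixed $l$, the summands are orthogonal in $j$. So the norm of the inner sum in $\ell^2_k(L^2)$ is at most $C|l|e^{-|l|}L^{-1}\|F\|$. Summing over $l$ and averaging over $g$ gives
$$\sum_k\mathcal D(F_k)\le2\mathcal D(F)+CL^{-2}\|F\|^2.$$

Lemma 10 applies to $F_k$, with $h=e^{-k}$, for all $k\ge k_0(L)$. Take $\Pi_L=\sum_{j<k_0+L}P_j$. Then
$$\|(1-\Pi_L)F\|^2\le\sum_{k\ge k_0}\|F_k\|^2\le\frac{L}{c_1}\sum_k\mathcal D(F_k),$$
which gives (7). ∎

## 6. Proof of Theorem 1 and its corollaries

**Theorem 1(a).** Assume that no obstruction holds, and let $E$ be as in §4. If $E$ were not bracket-generating, the foliation it generates would contradict Proposition 7, by (4). So Propositions 8 and 9 apply.

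Suppose $\lambda=0$, and choose unit vectors $F_j\in\mathcal S$ with $\mathcal E(F_j)\to0$. Each $g\in G$ is a finite product of flows of the $\sigma_k$, so $\|F_j^g-F_j\|\to0$. By (7),
$$\limsup_j\|(1-\Pi_L)F_j\|^2\le C/L.$$
By symmetry of $F_j$, the same holds in the second variable. Since $\Pi_L\otimes\Pi_L$ has finite rank, the sequence is precompact. A limit point is invariant, has norm one, and has mean zero. Lemma 6 gives (O1), a contradiction.

**Theorem 1(b).** Under (O1), subtract means from the functions in the invariant space, and take an orthonormal basis $(f_i)$ of the result. Each $\sigma_k$ acts by a skew matrix. Hence $F=\sum f_i\otimes f_i\in\mathcal S$ has $\mathcal E(F)=0$.

Under (O2), put $c_k=\omega(\sigma_k)$. Cartan's formula shows that $\omega$ is $G$-invariant. It therefore vanishes nowhere, and $\omega(g_*\sigma_k)=c_k$. Since the fields $g_*\sigma_k$ span, some $c_k$ is nonzero.

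Apply Dirichlet's approximation theorem to the periods of $\omega$. There are integers $t_n\ge1$ and closed forms $\eta_n\to0$ uniformly such that $t_n\omega-\eta_n$ has integer periods. Define
$$f_n(x)=\exp\Big(2\pi i\int^x(t_n\omega-\eta_n)\Big),\qquad F_n(x,y)=\operatorname{Re}\big(f_n(x)\overline{f_n(y)}\big).$$
Then $\sigma_kf_n=2\pi i\,(t_nc_k-\eta_n(\sigma_k))f_n$. Integrating this identity for an index with $c_k\ne0$ shows that $\int f_n\,dm\to0$.

The constants $t_nc_k$ cancel in $\sigma_k^{(2)}F_n$, so (1) gives $\mathcal E(F_n)\to0$. Also $\|F_n\|^2=\frac12+\frac12|\int f_n^2\,dm|^2\ge\frac12$. The projection onto $L^2_0\otimes L^2_0$ commutes with each $\sigma_k^{(2)}$ and changes $F_n$ by $o(1)$. Hence $\lambda=0$.

**Theorem 1(c).** It suffices to show that (O3) implies (O1) on these manifolds. Under (O3) there is a nowhere vanishing real 1-form, so the Euler characteristic is zero. This settles one case.

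Let $K$ be the simply connected compact group with Lie algebra $\mathfrak k$. By Cartan's development theorem [Sh, Ch. 3], the lift of $\omega$ to the universal cover is the pullback of the left Maurer–Cartan form by a submersion $\tilde M\to K$. Deck transformations correspond to left translations, through a homomorphism $\pi_1(M)\to K$. Let $\Gamma$ be the closure of its image.

If $\pi_1(M)$ is virtually solvable, then $\Gamma\ne K$. If $d\le3$, then $d=\dim K=3$. In that case $\tilde M\to K$ is a local isometry for the complete metric $|\omega|^2$, hence a covering. So $\tilde M$ is compact, $\pi_1(M)$ is finite, and again $\Gamma\ne K$.

We obtain a surjective submersion $M\to\Gamma\backslash K$ that carries the flows of the $\sigma_k$ to right translations. By the Peter–Weyl theorem, $\Gamma\backslash K$ has a finite-dimensional right-invariant space of smooth functions with a nonconstant member. Its pullback gives (O1). ∎

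For the corollaries we describe (O1) geometrically. An orthonormal basis of the invariant space defines a nonconstant map $\Phi:M\to\mathbb R^n$, equivariant for an orthogonal representation of $G$. The closure $K$ of the image of $G$ is a compact connected Lie group. The compact orbit $B=\Phi(M)$ is a $K$-orbit of positive dimension. The map $\Phi:M\to B$ is onto and has constant rank, so it is a submersion.

**Proof of Corollary 3.** Under (O1), the function $\langle\Phi(x),\Phi(y)\rangle$ is annihilated by all $\sigma_k^{(2)}$ and their brackets. It is therefore constant near the given pair. So the inner product is constant on an open subset of the connected analytic manifold $B\times B$, hence on all of it. This forces $B$ to be a point, a contradiction.

Under (O2) or (O3), the fields $Y$ with $\omega(Y)$ constant form a Lie algebra, by the equation for $d\omega$. All two-point brackets at $(x,y)$ then lie in the proper subspace $\{(v,w):\omega_x(v)=\omega_y(w)\}$. This is again a contradiction, so Theorem 1(a) applies.

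Finally, (A) and (A′) each imply the one-point Hörmander condition everywhere, and hence controllability. ∎

**Proof of Corollary 4.** We first show that (O1) implies (O2) when $\tilde M$ is contractible.

The quotient $[K,K]\backslash B$ is a torus on which $K$ acts by translations. If it has positive dimension, the pullback of a nonzero translation-invariant 1-form gives (O2).

Otherwise the compact semisimple group $[K,K]$ is transitive on $B$, so $\pi_1(B)$ is finite. By Ehresmann's theorem, $\tilde M$ then fibres over the closed simply connected manifold $\tilde B$, of dimension $n\ge1$. Let $j$ be the top degree in which the fibre has nonzero rational homology. The corner term $E^2_{n,j}\ne0$ of the Serre spectral sequence survives. Thus $H_{n+j}(\tilde M;\mathbb Q)\ne0$, a contradiction.

So (O2) is the only obstruction on the manifolds in the corollary. On $\mathbb T^d$, every closed 1-form is $(v+\nabla\chi)\cdot dx$, and a nowhere vanishing one has $v\ne0$. This proves (a).

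Integration gives $c_k=v\cdot\int\sigma_k\,dm$. Since (O2) requires some $c_k\ne0$, this proves (b).

A surface of negative Euler characteristic has no nowhere vanishing 1-form, which proves (c). ∎

**Example 1: mixing without (A′), (B′) or coexpansion.** Let $\alpha$ be the standard contact form on $S^3$, and let $\pi:S^3\to S^2$ be the Hopf map. Each $H\in C^\infty(S^2)$ determines a field $X_H$ that preserves $\alpha$, hence volume, and satisfies $\alpha(X_H)=H\circ\pi$. The map from the 1-jet of $H$ at $\pi(x)$ to $X_H(x)$ is an isomorphism.

Choose finitely many $H$ whose 1-jets span at every point, and span jointly at one pair of distinct points. Corollary 3 gives $\lambda>0$.

The flow preserves $\alpha$ and the Reeb field, and commutes with the Hopf action. So it is neither expanding nor coexpanding on average, and both (A′) and (B′) fail.

**Example 2: enhanced dissipation without an exponential rate.** On $\mathbb R^3/2\pi\mathbb Z^3$, let $v=(1,\sqrt2,\sqrt3)$. Take the coordinate fields $e_1,e_2,e_3$ and the two shears $\cos(x_j)\,v\times e_j$, for $j=1,2$. Then (O2) holds with $\omega=v\cdot dx$, so $\lambda=0$.

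A finite-dimensional invariant space is translation-invariant, so it is spanned by finitely many Fourier modes. If it contains a mode $k$ with $k\cdot(v\times e_j)\ne0$, it contains every $k+ne_j$, which is impossible. So each of its modes is parallel to $v$, and hence is zero. The noise is therefore dissipation enhancing by [CHV].

## 7. Proof of Theorem 2

**(i).** Put $F_t=\mathbb E[S_tf\otimes S_tf]$. By (3), $F\in L^2_{\rm loc}([0,\infty);H^1(M^2))$. Itô's product rule gives
$$\partial_tF=\tfrac12\sum_k(\sigma_k^{(2)})^2F+\kappa\,\mathrm{div}_x(a\nabla_xF)+\kappa\,\mathrm{div}_y(a\nabla_yF)-b^{(2)}F. \tag{15}$$
This holds first against product test functions, and then in $H^{-1}$ by density. The field $b^{(2)}$ is defined in the same way as $\sigma_k^{(2)}$.

Each $F_t$ is symmetric with zero marginals. By (1), the inequality $\mathcal E(F)\ge\lambda\|F\|^2$ extends to such functions in $H^1$. Testing (15) with $F$ gives
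$$\tfrac12\tfrac d{dt}\|F\|^2\le-\lambda\|F\|^2-\kappa\|\nabla F\|^2. \tag{16}$$
Thus $\|F_t\|\le e^{-\lambda t}\|f\|^2$. Pairing with $g\otimes g$ proves (i).

**(ii).** Let $(e_j)$ be an orthonormal basis of $L^2_0$ with $-\Delta e_j=\beta_je_j$. Let $\pi_N$ be the projection onto the modes with $\beta_j\le N^2$. Its rank is at most $CN^d$ for all $N>0$. Since $S_t$ is a contraction, for $N\ge1$
$$\|S_t\|_{H^s\to H^{-s}}\le\|\pi_NS_t\pi_N\|+2N^{-s}.$$

Put $\tilde a=\kappa a+Q/2$, and let $P_{t,T}$ be the propagator of $\partial_tv=\mathrm{div}(\tilde a\nabla v)-b\cdot\nabla v$. Then $P_{t,T}S_tf=\mathbb E[S_Tf\mid\mathcal F_t]$. Doob's inequality in Hilbert–Schmidt norm and (i) give
$$\mathbb E\sup_{t\le T}\|\pi_NP_{t,T}S_t\pi_N\|^2\le CN^{2d}e^{-\lambda T}.$$

For $g\in H^1$, the function $w(r)=P^*_{T-r,T}g-g$ satisfies $w(0)=0$ and
$$\tfrac12\tfrac d{dr}\|w\|^2\le\tfrac14\langle\tilde a\nabla g,\nabla g\rangle+\|b\|_\infty\|\nabla g\|\,\|w\|.$$
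Hence $\|\pi_N(1-P_{t,T})\|\le CN\sqrt{T-t}$ for $T-t\le1$, uniformly in $\kappa$.

Divide $[n,n+1]$ into $\lceil N^{2+2s}\rceil$ equal intervals. On each, apply these bounds with $T$ its right endpoint. We obtain
$$\mathbb E\sup_{n\le t\le n+1}\|S_t\|^2_{H^s\to H^{-s}}\le C\big(N^{2d+2+2s}e^{-\lambda n}+N^{-2s}\big).$$
The choice $N^{2d+2+4s}=e^{\lambda n}$ bounds this by $Ce^{-\lambda sn/(d+1+2s)}$. The operator norm is at most $1$, so the same bound holds for its $p$-th power. Multiplying by $e^{p\gamma(n+1)}$ and summing over $n$ proves (ii).

**(iii).** For $\varepsilon>0$ put
$$\Psi_t=\sum_je^{-\varepsilon\beta_j}\,\mathbb E[S_te_j\otimes S_te_j],\qquad y(t)=\sum_je^{-\varepsilon\beta_j}\,\mathbb E\|S_te_j\|^2.$$
The function $\Psi$ solves (15). Its initial value is the heat kernel at time $\varepsilon$ minus $1$, which has $L^1$ norm at most $2$.

Equation (15) is parabolic in divergence form with divergence-free drift, so it contracts $L^1$. Nash's inequality [N] for mean-zero functions on $M^2$ reads
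$$\|\Psi\|^{2+2/d}\le C\|\nabla\Psi\|^2\|\Psi\|_{L^1}^{2/d}.$$
With (16), it gives $\|\Psi_1\|\le C\kappa^{-d/2}$. Using (16) again,
$$\|\Psi_t\|\le B_T:=C\kappa^{-d/2}e^{-\lambda T}\qquad(t\ge T\ge1).$$

The part of $y$ carried by the modes $\beta_i\le N^2$ equals $\langle\Psi_t,\sum_{\beta_i\le N^2}e_i\otimes e_i\rangle$. It is at most $CN^{d/2}B_T$. So (3) gives, for every $N>0$ and a.e. $t\ge T$,
$$y'\le-2\kappa N^2\big(y-CN^{d/2}B_T\big).$$
Choose $N$ so that the bracket equals $y/2$. Then $y'\le-c\kappa B_T^{-4/d}y^{1+4/d}$, and therefore $y(T+1)\le C\kappa^{-d/4}B_T$.

As $\varepsilon\to0$, $y(t)$ increases to the expected squared Hilbert–Schmidt norm of $S_t$. Hence
$$\mathbb E\|S_t\|^2_{L^2\to L^2}\le C\kappa^{-3d/4}e^{-\lambda t},$$
where the case $t\le2$ is trivial. The operator norm is nonincreasing in $t$ and at most $1$. Summing over unit intervals as in (ii) proves (iii).

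**Converse.** When $b=0$, equation (15) reads $\partial_tF=-A_\kappa F$. Here $A_\kappa$ is nonnegative and self-adjoint, and its quadratic form is at most $\mathcal E(F)+C\kappa\|\nabla F\|^2$. The hypothesis gives
$$\langle e^{-tA_\kappa}(f\otimes f),f\otimes f\rangle=\mathbb E\langle S_tf,f\rangle^2\le\|f\|^2C_{f,\kappa}e^{-\gamma t}.$$
So the spectral measure of $f\otimes f$ is supported in $[\gamma,\infty)$. The closed span of these tensors contains $\mathcal S$. Therefore
$$\mathcal E(F)+C\kappa\|\nabla F\|^2\ge\gamma\|F\|^2\quad\text{for all }F\in\mathcal S.$$
Letting $\kappa\to0$ gives $\lambda\ge\gamma$. ∎
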